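\documentclass[11pt,leqno,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,top=2.5cm,bottom=2.5cm,right=2cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{ex}{Example}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\id}{\mathrm{id}}

\title{Smooth billiards with singular invariant curves of irrational rotation number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth strictly convex billiard table is a $C^\infty$ limit of tables having an invariant curve on which the dynamics is conjugate to an irrational rotation, and which has no tangent line at uncountably many points of each of its arcs. Singular curves with minimal dynamics were known only for $C^1$ twist maps. The result answers a question of Fayad and Krikorian in every class $C^r$, $2\le r\le\infty$. The same construction gives singular curves with Denjoy dynamics. For every rational rotation number we also deform the circle so that the corners of the invariant curve form any prescribed invariant discrete set. The proofs combine a local string construction with a rescaling of the return map near a separatrix.
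\end{abstract}
\maketitle

\section{Introduction}

An essential (that is, homotopically non-trivial) invariant curve of a symplectic twist map divides the annulus into two invariant regions. Birkhoff \cite{Bir} proved that it is the graph of a Lipschitz function. For rational rotation numbers this cannot be improved, since a cycle of saddle connections is an invariant curve with corners.

Whether a curve without periodic points can fail to be differentiable is a problem going back to Mather (see \cite{Cetraro}). Arnaud \cite{Ar11,Ar14} constructed such curves for $C^1$ and $C^2$ twist maps, and Wang \cite{W1,W2} has recently done so for $C^\infty$ maps of standard type. All these curves have wandering intervals, and in Wang's $C^\infty$ example the singular points form a single wandering orbit. Avila and Fayad \cite{AF} found a non-differentiable curve with \emph{minimal} dynamics for a $C^1$ twist map. Fayad and Krikorian \cite[Question 26]{FK} ask whether a curve with minimal dynamics can fail to be $C^1$ when the map is $C^r$ with $r\ge2$, or analytic. This question is left open in \cite{W1,W2}.

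For billiard maps the known examples are more limited. Arnold and Bialy \cite{AB} built $C^2$ tables with non-smooth convex caustics. The work closest to ours is that of Baranzini \cite{Bar}. He constructs smooth deformations of the circle with an invariant curve of rotation number $1/2$ whose corners form a discrete set. This set can accumulate on any given centrally symmetric closed set with empty interior.

Here we construct $C^\infty$ tables with a singular invariant curve of irrational rotation number. The dynamics on the curve is minimal, the singular set is dense and uncountable, and the tables are dense among all smooth strictly convex ones (Theorem \ref{thm:main}). In particular the question of Fayad and Krikorian has a positive answer for $2\le r\le\infty$. We also extend Baranzini's deformations to all rational rotation numbers, with an exactly prescribed singular set (Theorem \ref{thm:rational}).

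Section \ref{sec:example} describes the mechanism on an example, and Section \ref{sec:results} contains the statements. Theorem \ref{thm:rational} is proved in Section \ref{sec:rational}, and Theorem \ref{thm:main} in Section \ref{sec:main}.

\subsection{A motivating example}\label{sec:example}
A limit of curves with corners is usually not singular, because the corners flatten along the way. The following example, which is not used in the proofs, suggests how to prevent this.

\begin{ex}\label{ex:stairs}
In a non-circular ellipse, consider the oriented lines which pass through one focus and have the other focus on their left or on the line itself. They form an invariant curve with two corners, located at the hyperbolic orbit along the major axis. Near a corner, the square of the billiard map is modelled on the saddle $(u,s)\mapsto(\Lambda u,s/\Lambda)$, and the curve on the union of the two positive half-axes.

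The invariant hyperbolae $us=\eps$ round off the corner. However, the saddle also preserves the staircase with horizontal and vertical sides whose lower vertices are
\[
\sqrt\eps\,(\Lambda^{n/N},\Lambda^{-n/N}),\qquad n\in\Z .
\]
Each of these vertices is a copy of the original corner. Let us tilt the sides slightly and round off the upper vertices, in an invariant way. The lower angles hardly change. At distance of order one from the saddle, each smooth piece of the new curve is $O(\eps)$-close to an axis in every $C^r$ norm. One may therefore hope to join the staircase leaving one saddle to the staircase reaching the next by a $C^\infty$-small change of the table. The new curve would have many corners, some almost as sharp as the old ones, and the operation could be repeated.
\end{ex}

\subsection{Main results}\label{sec:results}
Let $\TT=\R/2\pi\Z$. A \emph{table} is a compact convex set $\Omega\subset\R^2$ whose boundary is $C^\infty$ and has positive curvature. We identify it with its support function $h\in C^\infty(\TT)$, which satisfies $\rho=h+h''>0$. Tables carry the $C^\infty$ topology.

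We denote by $(x,y)\in\TT\times\R$ the line $\{z:\langle z,e^{ix}\rangle=y\}$, oriented by $ie^{ix}$. The lines meeting the interior of $\Omega$ form the annulus
\[
\mathcal C=\{(x,y): -h(x+\pi)<y<h(x)\}.
\]
The billiard map $T:\mathcal C\to\mathcal C$ sends a line to its reflection at the point where it leaves $\Omega$. It is a smooth area-preserving twist map.

By an \emph{invariant curve} we always mean an essential one. It is the graph of a Lipschitz function $f:\TT\to\R$, and convergence of curves means uniform convergence of these functions. A point of the curve is \emph{singular} if $f$ is not differentiable there. Equivalently, the curve has no tangent line at that point, so the notion does not depend on the coordinates. A singular point is a \emph{corner} if both one-sided derivatives exist.

An invariant curve is \emph{periodic} if all its points are periodic. The circle has a periodic curve for each rational rotation number in $(0,1)$, and a body of constant width has one with rotation number $1/2$. A set is \emph{discrete} if each of its points is isolated in it; it need not be closed.

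\begin{thm}\label{thm:rational}
Let $\Gamma$ be a periodic curve of a table $\Omega$, and let $S\subset\Gamma$ be a non-empty discrete $T$-invariant set. There is a smooth family of tables $\Omega_\tau$, $\tau\in[-1,1]$, with invariant curves $\Gamma_\tau$ such that
\begin{itemize}
\item $\Omega_0=\Omega$ and $\Gamma_0=\Gamma$;
\item $\Gamma_\tau$ contains $S$ and has the same rotation number as $\Gamma$;
\item for $\tau\neq0$ the singular set of $\Gamma_\tau$ is exactly $S$, and each point of $S$ is a corner and a hyperbolic periodic point.
\end{itemize}
\end{thm}

A discrete subset of a curve is countable and nowhere dense. Our main result shows that singular sets need have neither property, and need not involve periodic orbits.

\begin{thm}\label{thm:main}
Every $C^\infty$ neighbourhood of every table $\Omega$ contains a table with an invariant curve such that
\begin{itemize}
\item the billiard map on the curve is topologically conjugate to an irrational rotation;
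\item every arc of the curve contains a Cantor set of singular points.
\end{itemize}
The neighbourhood also contains a table with an invariant curve which has irrational rotation number, a wandering arc and a Cantor set of singular points. If $\Omega$ has a periodic curve, both kinds of curve can be taken arbitrarily close to it.
\end{thm}

\begin{rem}
Theorem \ref{thm:rational}, applied to the diameters of a circle, gives the singular sets of \cite[Theorem 2]{Bar}. The construction in \cite{Bar} also determines all the $2$-periodic orbits, which we do not attempt. Theorem \ref{thm:main}, applied to a circle, gives a dense set of rotation numbers in $(0,1)$. It does not prescribe the rotation number exactly or provide one-parameter families, and it says nothing about analytic tables or maps.
\end{rem}

\begin{rem}
The singular set of an invariant curve is always meagre and of measure zero \cite[Theorem 1]{Ar09}. The curves of Theorem \ref{thm:main} do not come from convex caustics, because the support function of a planar convex set is differentiable outside a countable set.
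\end{rem}

\begin{rem}
Several ingredients of the proofs are classical. Passing to the limit through rational rotation numbers is the scheme of Anosov and Katok \cite{AK}. The sums in \eqref{eq:variation} below are Melnikov potentials; see \cite{RR} for billiards. Lemma \ref{lem:rescale} is a form of the separatrix map \cite{TZ}, and realising an arbitrary function in a rescaled return map is an idea familiar from \cite{GTS}. Smooth invariant circles accumulating on an unsplit separatrix are studied in \cite{KW}. In Lemma \ref{lem:model} we recover a potential from a circle map, as in Herman's formula \cite{Her}, which also underlies \cite{Ar11,Ar14,AF,W1}. The new step is Proposition \ref{prop:step}, which multiplies the corners of an invariant curve with an arbitrarily small loss in their size.
\end{rem}

\section{Proof of Theorem \ref{thm:rational}}\label{sec:rational}

We use the generating function of Bialy and Mironov \cite{BM}. The boundary point with outer normal $e^{i\psi}$ is $(h(\psi)+ih'(\psi))e^{i\psi}$. The lines reaching and leaving it at an angle $\theta\in(0,\pi)$ with the boundary are $\Phi_-(\psi,\theta)$ and $\Phi_+(\psi,\theta)$, where
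\begin{equation}\label{eq:Phi}
\Phi_\pm(\psi,\theta)=(x_\pm,y_\pm)=\bigl(\psi\pm\theta,\ h(\psi)\cos\theta\pm h'(\psi)\sin\theta\bigr).
\end{equation}
Both maps are diffeomorphisms onto $\mathcal C$, and $T=\Phi_+\Phi_-^{-1}$. These formulas also define a lift of $T$, still denoted by $T$, which commutes with $D(x,y)=(x+2\pi,y)$. Differentiating \eqref{eq:Phi} gives
\begin{equation}\label{eq:exact}
y_+dx_+-y_-dx_-=d\bigl(2h(\psi)\sin\theta\bigr),\qquad
\frac{\partial x_+}{\partial y_-}=-\frac{2}{\rho(\psi)\sin\theta}<0 .
\end{equation}

If the graph $\Gamma$ of $f$ is invariant, we write $T(x,f(x))=(g(x),f(g(x)))$. The map $g$ is an increasing bi-Lipschitz homeomorphism. Invariance is equivalent to the existence of a continuous function $\delta:\TT\to(0,\pi)$ such that
\begin{equation}\label{eq:invariance}
f(\psi\pm\delta(\psi))=h(\psi)\cos\delta(\psi)\pm h'(\psi)\sin\delta(\psi).
\end{equation}
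In that case $g(\psi-\delta(\psi))=\psi+\delta(\psi)$, so $\delta$ has Lipschitz constant less than $1$.

Throughout, remainders $O(\cdot)$ in expansions of smooth maps hold in every $C^r$ norm on compact sets. Given $w\in C^\infty(\TT)$, define a function $\chi$ on $\mathcal C$ by
\[
\chi(\Phi_-(\psi,\theta))=2w(\psi)\sin\theta .
\]
Write the billiard map of $h+\eps w$ as $T_{h+\eps w}=T\circ(\id+\eps X+O(\eps^2))$. When the first identity in \eqref{eq:exact} is differentiated at $\eps=0$, the terms due to the motion of $x_+$ cancel, and we are left with $X^ydx-X^xdy=d\chi$. Since $T$ preserves area, it follows that for each $n\ge1$
\begin{equation}\label{eq:variation}
T_{h+\eps w}^n=T^n\circ\bigl(\id+\eps(-\Sigma_y,\Sigma_x)+O(\eps^2)\bigr),\qquad
\Sigma=\sum_{k=0}^{n-1}\chi\circ T^k .
\end{equation}
On the open part of $\Gamma$ where $f$ is smooth, $\psi$ is a smooth coordinate. Hence $\chi|_\Gamma$ can be any smooth function with compact support in this part.

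The next lemma is a local version of the string construction. It makes an almost invariant graph invariant, and needs smoothness only where invariance fails.

\begin{lemma}\label{lem:string}
Let the graph of $f$ be an invariant curve of $h$. Let $I\subsetneq\TT$ be a finite union of disjoint compact intervals, near which $f$ is smooth. Let $h_m\to h$ be tables, and let $f_m,\hat f_m$ be continuous functions on $\TT$. Suppose that the billiard map of $h_m$ sends the graph of $f_m$ onto that of $\hat f_m$, inducing a map $\hat g_m$ on the first coordinate. Assume that
\begin{itemize}
\item $f_m=\hat f_m$ outside $I$;
\item $f_m\to f$ and $\hat f_m\to f$ in $C^\infty$ on a neighbourhood of $I$;
\item $f_m-\hat f_m$ has zero integral on each component of $I$ (this is automatic if $I$ is an interval).
\end{itemize}
Then for large $m$ the graph of $f_m$ is invariant for a table $\tilde h_m$, and $\tilde h_m\to h$. The induced circle map $g_m$ satisfies
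\[
\|g_m-\hat g_m\|_\infty\le C\|f_m-\hat f_m\|_\infty
\]
with $C$ independent of $m$. Moreover $\tilde h_m=h_m$ outside the compact set of angles $\psi$ at which the lines $(x,\hat f_m(x))$, $x\in I$, are reflected off the boundary of $h_m$.

The same holds for a real parameter $\tau\to0$ in place of $m\to\infty$. If $h_\tau$, and $f_\tau,\hat f_\tau$ near $I$, depend smoothly on $\tau$, then so does $\tilde h_\tau$.
\end{lemma}

\begin{proof}
The map $\hat g_m$ is continuous, injective and of degree one, hence an increasing homeomorphism. So there is a $1$-Lipschitz function $\hat\delta_m$ whose graph is sent onto the graphs of $f_m$ and $\hat f_m$ by the maps $\Phi_-$ and $\Phi_+$ of $h_m$. Integrating \eqref{eq:exact} along this graph, we find primitives $P_m,\hat P_m$ of $f_m,\hat f_m$ on $\R$ such that
\[
\hat P_m(\psi+\hat\delta_m)-P_m(\psi-\hat\delta_m)=2h_m\sin\hat\delta_m .
\]
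The right-hand side is periodic, so $f_m$ and $\hat f_m$ have the same mean. This proves the claim in parentheses. In all cases $f_m-\hat f_m$ has a smooth periodic primitive $\Delta_m$ supported in $I$, and $\Delta_m\to0$ in $C^\infty$. Set
\[
\hat H_m(\psi,\theta)=\frac{\hat P_m(\psi+\theta)-P_m(\psi-\theta)}{2\sin\theta},\qquad
H_m=\hat H_m+\frac{\Delta_m(\psi+\theta)}{2\sin\theta}.
\]
Any function of the form $H=(P_+(\psi+\theta)-P_-(\psi-\theta))/(2\sin\theta)$ satisfies
\begin{equation}\label{eq:H}
P_\pm'(\psi\pm\theta)=H\cos\theta+(H_\theta\pm H_\psi)\sin\theta .
\end{equation}
On the graph of $\hat\delta_m$ we have $\hat H_m=h_m$. Adding the two identities \eqref{eq:H} and comparing with \eqref{eq:Phi}, we also get $\partial_\theta\hat H_m=0$ there. Let $H$ be the function built like $\hat H_m$ from $h$ and $f$, so that $H=h$ and $H_\theta=0$ on the graph of $\delta$.

Let $J$ be a small compact neighbourhood of $\{\psi:\psi+\delta(\psi)\in I\}$. We apply $\Phi_+^{-1}$ and the inverse billiard map to the graph of $\hat f_m$. This shows that $\hat\delta_m\to\delta$ in $C^\infty$ on $J$, and that $f_m\to f$ in $C^\infty$ near $g^{-1}(I)$. Thus $\hat H_m$ and $H_m$ tend to $H$ in $C^\infty$ near the graph of $\delta|_J$.

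The function $H\sin\theta$ solves the wave equation. On the graph of $\delta|_J$ we therefore have
\[
H_{\psi\psi}+H=H_{\theta\theta},\qquad H_{\psi\theta}=-\delta'H_{\theta\theta},\qquad h''=H_{\psi\psi}+\delta'H_{\psi\theta},
\]
and so $H_{\theta\theta}=\rho/(1-\delta'^2)>0$. By the implicit function theorem, for $\psi\in J$ the function $\partial_\theta H_m(\psi,\cdot)$ has a unique zero $\delta_m(\psi)$ near $\delta(\psi)$. Moreover $\delta_m\to\delta$ in $C^\infty(J)$, and
\[
|\delta_m-\hat\delta_m|\le C\|\Delta_m\|_{C^1}\le C'\|f_m-\hat f_m\|_\infty .
\]

Put $\tilde h_m(\psi)=H_m(\psi,\delta_m(\psi))$ on $J$. If $\psi+\hat\delta_m(\psi)\notin I$, uniqueness gives $\delta_m(\psi)=\hat\delta_m(\psi)$ and $\tilde h_m(\psi)=h_m(\psi)$. This is the case near $\partial J$, so we may extend $\delta_m$ and $\tilde h_m$ by $\hat\delta_m$ and $h_m$. Then $\tilde h_m\to h$ in $C^\infty$, and $\tilde h_m$ is a table for large $m$.

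The triple $(\tilde h_m,f_m,\delta_m)$ satisfies \eqref{eq:invariance}. On $J$ this follows from \eqref{eq:H}, and outside $J$ from the equality $f_m=\hat f_m$ off $I$. Since $g_m=2(\id-\delta_m)^{-1}-\id$, and similarly for $\hat g_m$, the estimate on $g_m-\hat g_m$ follows from a uniform positive lower bound for $1-\delta_m'$ on $J$. Every step preserves smooth dependence on a parameter.
\end{proof}

With a rotation number $p/q\in(0,1)$ in lowest terms we associate the maps
\begin{equation}\label{eq:FB}
F=T^qD^{-p},\qquad B=T^jD^{-l},\qquad\text{where } jp-lq=1 .
\end{equation}
Note that $T=B^pF^{-l}$ and $D=B^qF^{-j}$. On the lift of an invariant curve of rotation number $p/q$, the map $F$ fixes the periodic points. The map $B$ sends each of them to the next point on the right in the lift of its orbit.

Near a periodic curve, a perturbation of the table creates a pendulum.

\begin{lemma}\label{lem:pendulum}
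Let the graph $\Gamma$ of $f$ be a periodic curve of rotation number $p/q$. Then $f$ is smooth, and $\kappa(x)=-\partial_y(x\circ F)(x,f(x))$ is positive. Given $w$, set
\[
W(x)=-\sum_{k=0}^{q-1}\chi\bigl(T^k(x,f(x))\bigr).
\]
Let $F_\eps$ be the map $F$ of the table $h+\eps^2w$. In the coordinates $(x,v)$ defined by $y=f(x)-\eps v$, we have
\begin{equation}\label{eq:pendulum}
F_\eps=\id+\eps X+O(\eps^2),\qquad X=\bigl(\kappa v,\ W'-\tfrac12\kappa'v^2\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Along almost every orbit in $\Gamma$ the function $f$ is differentiable. In the frames $(1,f'),(0,1)$ the matrix of $dT$ is then upper triangular. Its diagonal entries are $g'$ and $1/g'$, and its upper entry is negative by \eqref{eq:exact}. Multiplying $q$ such matrices gives $\kappa\ge c>0$ almost everywhere, hence everywhere. The implicit function theorem, applied to $x\circ F=x$, shows that $f$ is smooth.

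Put $\eta=y-f(x)$. The map $F$ preserves area and fixes $\{\eta=0\}$ pointwise, so
\[
F(x,\eta)=\bigl(x-\kappa\eta+O(\eta^2),\ \eta+\tfrac12\kappa'\eta^2+O(\eta^3)\bigr).
\]
Now apply \eqref{eq:variation} with $\eps^2$ in place of $\eps$, note that $\Sigma=-W$ on $\Gamma$, and substitute $\eta=-\eps v$.
\end{proof}

The field $X$ has Hamiltonian $\frac12\kappa v^2-W$. By the convergence of Euler's scheme,
\begin{equation}\label{eq:euler}
(F_{t/m})^m\longrightarrow\exp(tX)\qquad(m\to\infty)
\end{equation}
on compact subsets of the domain of the flow. The convergence is $C^\infty$ in $(x,v,t)$, because the jets of the iterates obey an Euler scheme for the variational equations.

Suppose that $w$ and $w'$ vanish at the $q$ reflections of the orbit of $(x_0,f(x_0))$, and that $W''(x_0)>0$. Then this orbit is unchanged by the perturbation. The point $(x_0,0)$ is a saddle of $X$, with separatrices $v=\pm\sqrt{2W/\kappa}$. By \eqref{eq:euler}, for small $\eps>0$ it is a hyperbolic fixed point of $F_\eps$. Its eigenvalues are close to $1$, hence positive.

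The map $F_\eps$ has the same invariant manifolds as its positive powers. Near $x_0$ the unstable and stable manifolds are therefore graphs $v^u_\eps$ and $v^s_\eps$, over an interval independent of $\eps$. Local invariant manifolds are given by the implicit function theorem \cite{Irw}. Hence \eqref{eq:euler} shows that the functions $(x,t)\mapsto v^{u,s}_{t/m}(x)$, $t\in[1,2]$, are bounded in every $C^r$ norm, uniformly in $m$. Since $t\partial_t=\eps\partial_\eps$, we obtain
\begin{equation}\label{eq:conormal}
|\partial_x^{r}(\eps\partial_\eps)^k v^{u,s}_\eps|\le C_{r,k}\qquad\text{for all } r,k\ge0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:rational}]
Suppose first that $S$ is the orbit of one point $(x_0,f(x_0))$. Let $K$ be a compact interval containing $x_0$ in its interior, such that $K,g(K),\dots,g^{q-1}(K)$ are disjoint in $\TT$. Denote their union by $O(K)$. Choose $w$ so that $\chi|_\Gamma$ is supported over the interior of $K$ and equals $-(x-x_0)^2$ near $x_0$.

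Put $\eps=e^{-1/\tau^2}$, and let $T_\tau$ be the billiard map of $h+\eps^2w$. By \eqref{eq:conormal}, the functions $\eps v^{u,s}_\eps(x)$ are smooth in $(x,\tau)$ and vanish at $\tau=0$. Fix a cut-off function $\zeta$ with small support, equal to $1$ near $x_0$. Let $\sigma_\tau$ be the graph over $K$ of the function
\[
f-\eps\zeta v^s_\eps\quad(x\le x_0),\qquad f-\eps\zeta v^u_\eps\quad(x\ge x_0).
\]
For small $\tau$ and $0\le k\le q$, the arc $T_\tau^k\sigma_\tau$ is a graph over $g^k(K)$ which agrees with $\Gamma$ near its ends. Let $\Gamma_\tau$ be obtained from $\Gamma$ by substituting these arcs for $0\le k<q$. Then $T_\tau\Gamma_\tau$ is $\Gamma_\tau$ with $\sigma_\tau$ replaced by $F_\eps\sigma_\tau$. Near $x_0$ both arcs lie on the invariant manifolds. They therefore differ only over two fixed compact intervals $I_\pm$ in the interior of $K$, one on each side of $x_0$.

By \eqref{eq:exact}, $F_\eps^*(y\,dx)-y\,dx=d\mathcal A_\eps$, where $\mathcal A_\eps$ is the sum of $2(h+\eps^2w)\sin\theta$ over $q$ consecutive reflections. The signed area between the two arcs over $I_\pm$ is thus a difference of values of $\mathcal A_\eps$, taken at the points of $\Gamma$ over $x_0$ and over an endpoint of $K$. The orbits of these points are unperturbed, and $w$ vanishes along them. So the area is independent of $\eps$, and it is zero for $\eps=0$.

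Lemma \ref{lem:string} now gives a smooth family of tables $h_\tau$, with $h_0=h$, for which $\Gamma_\tau$ is invariant. It agrees with $h+\eps^2w$ near the reflections of $S$. For small $\tau\ne0$ the orbit $S$ is thus hyperbolic, and $\Gamma_\tau$ has corners on $S$ and is smooth elsewhere. Let $f_\tau$ and $\delta_\tau$ be the functions in \eqref{eq:invariance}. Then $f_\tau-f$ is supported in $O(K)$, while $h_\tau-h$ and $\delta_\tau-\delta$ are supported in
\[
O^*(K)=\{\psi:\psi-\delta(\psi)\in O(K)\}.
\]
By monotonicity, $\id\pm\delta_\tau$ maps $O^*(K)$ onto $O(K)$.

Now let $S$ be arbitrary. Its image in the circle $\Gamma/T$ is discrete, hence countable. Surround each point of the image by a short interval, of radius less than a third of its distance from the other points. This gives intervals $K_n$, one for each orbit in $S$, with pairwise disjoint sets $O(K_n)$. Let $(h_{n,\tau},f_{n,\tau},\delta_{n,\tau})$ be the families constructed above.

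Fix a small $c>0$. After rescaling $\tau$ in the $n$-th family, we may assume that the following are less than $c2^{-n}$ for $|\tau|\le1$: the $C^{n+2}$ norm of $h_{n,\tau}-h$ in $(\psi,\tau)$, the Lipschitz norm of $f_{n,\tau}-f$, and the supremum of $|\delta_{n,\tau}-\delta|$. Set $h_\tau=h+\sum_n(h_{n,\tau}-h)$, and define $f_\tau$ and $\delta_\tau$ in the same way. Then $h_\tau$ is a smooth family of tables.

Equation \eqref{eq:invariance} holds for the sums. Indeed, on $O^*(K_n)$ it is the equation of the $n$-th family, and outside these sets it is the original one. The Lipschitz constants are summable, so the one-sided derivatives of $f_\tau$ can be computed term by term. For $\tau\neq0$ they differ exactly on $S$. Finally, $h_\tau=h_{n,\tau}$ near the reflections of the $n$-th orbit, which therefore remains hyperbolic and of rotation number $p/q$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

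The curves of Theorem \ref{thm:main} will be limits of curves of the following kind. An invariant curve $\Gamma$ of rotation number $p/q$ is a \emph{chain} if
\begin{itemize}
\item it contains exactly one periodic orbit, and this orbit is hyperbolic;
\item $f$ is smooth on each closed interval between consecutive periodic points;
\item $F=T^qD^{-p}$ moves every non-periodic point of $\Gamma$ to the right.
\end{itemize}
The open arcs between consecutive periodic points are the \emph{links}. Each link is a branch of the unstable manifold of its left end, and a branch of the stable manifold of its right end. In particular the eigenvalues of $dF$ at the periodic points are positive. Each periodic point is a corner, whose right and left tangents are the unstable and stable directions. The \emph{size} of a corner is $|f'(x^+)-f'(x^-)|$.

A chain can be built from a single approximate link.

\begin{lemma}\label{lem:closing}
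Let $\Gamma$ be an invariant curve of $h$. Let $\sigma\subset\Gamma$ be a compact arc, over an interval shorter than $2\pi$, near which $\Gamma$ is smooth. Let $h_m\to h$ be tables with billiard maps $T_m$. Define $F_m,B_m$ as in \eqref{eq:FB}, using integers with $j_mp_m-l_mq_m=1$ and $q_m\ge2$. Let $\sigma_m$ be a smooth arc from a hyperbolic fixed point $a_m$ of $F_m$ to $B_ma_m$. Assume the following.
\begin{itemize}
\item[(a)] For $0\le k\le q_m$, the arc $T_m^k\sigma_m$ is the graph of a smooth function, run from left to right. All these arcs lie in an $o(1)$-neighbourhood of $\Gamma$.
\item[(b)] The arcs $\sigma_m$ and $F_m\sigma_m$ tend to $\sigma$ in $C^\infty$. They differ only over a fixed compact interval $I$ in the interior of the projection of $\sigma$.
\item[(c)] We have $x(F_mz)>x(z)$ at every interior point $z$ of $\sigma_m$. The maximal vertical distance $e_m$ between $\sigma_m$ and $F_m\sigma_m$ satisfies
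\[
e_m=o\bigl(\min\{x(F_mz)-x(z): z\in\sigma_m,\ x(F_mz)\in I\}\bigr).
\]
\end{itemize}
Then for large $m$ the arcs $T_m^k\sigma_m$, $0\le k<q_m$, are the closed links of a chain $\Gamma_m$ of a table $\tilde h_m$, with $\tilde h_m\to h$ and $\Gamma_m\to\Gamma$. The billiard map of $\tilde h_m$ agrees with $T_m$ near the periodic orbit. Its return map $\tilde F_m$ satisfies $|x\circ\tilde F_m-x\circ F_m|\le Ce_m$ on $\sigma_m$.
\end{lemma}

\begin{proof}
The arc $T_m^kD^r\sigma_m$ joins $B_m^na_m$ to $B_m^{n+1}a_m$, where $n=kp_m+rq_m$. Each integer $n$ has exactly one such representation with $0\le k<q_m$. By (a), the corresponding arcs form the graph $\Gamma_m$ of a continuous $2\pi$-periodic function, and $\Gamma_m\to\Gamma$. The curve $T_m\Gamma_m$ is obtained by replacing the translates of $\sigma_m$ by those of $F_m\sigma_m$. By (b), Lemma \ref{lem:string} applies and gives $\tilde h_m$.

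The new billiard map agrees with $T_m$ near every point of $\Gamma_m$ whose image under $T_m$ is not over $I+2\pi\Z$. This includes the periodic orbit. For $z\in\sigma_m$ we thus have $\tilde F_mz=F_mz$, unless $x(F_mz)\in I$. In that case only the last reflection changes, and the first coordinate changes by at most $Ce_m$. By (c), $\tilde F_m$ moves every interior point of $\sigma_m$ to the right. The same holds on the other links, since $\tilde F_m$ commutes with the new billiard map.
\end{proof}

We shall obtain the approximate links as follows. Let $A$ be a local diffeomorphism of the plane with hyperbolic saddles $z_0,z_1$, joined by an invariant arc $\gamma$. Suppose that $\gamma$ is the graph of a smooth function on a compact interval, and that $A$ moves its interior points from $z_0$ towards $z_1$. Let $A_m\to A$ in $C^\infty$ near $\gamma$. Then $A_m$ has a unique fixed point $z_n^m$ near $z_n$, for $n=0,1$. It is hyperbolic, and compact pieces of its invariant manifolds converge in $C^\infty$ to those of $z_n$.

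Over the middle third of the interval, interpolate with a fixed cut-off function between the unstable manifold of $z_0^m$ and the stable manifold of $z_1^m$. This gives graphs $\gamma_m$ from $z_0^m$ to $z_1^m$, tending to $\gamma$ in $C^\infty$. We call them \emph{spliced arcs}. Their first and last thirds lie on invariant manifolds, so they have the following property.
\begin{itemize}
\item[$(*)$] On end pieces of length independent of $m$, the arcs $\gamma_m$ and $A_m\gamma_m$ coincide, and $A_m$ moves the interior points forward along $\gamma_m$.
\end{itemize}
Property $(*)$ also holds for maps which tend to the identity in $C^1$, fix the two saddles, and have $A_m$ as a positive power.

\begin{prop}\label{prop:start}
If $\Gamma$ is a periodic curve of $h$, there are tables tending to $h$ with chains tending to $\Gamma$.
\end{prop}

\begin{proof}
Since $\Gamma/T$ is a smooth circle, there is a smooth $T$-invariant function $W\ge0$ on $\Gamma$ which vanishes on exactly one orbit, with $W''>0$ there. Choose $w$ with $\chi|_\Gamma=-W/q$, and apply Lemma \ref{lem:pendulum} with $\eps=1/m$. The orbit $\{W=0\}$ is unchanged by the perturbation.

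Let $x_0<x_1$ be consecutive zeros of $W$, and let $\gamma$ be the separatrix $v=\sqrt{2W/\kappa}$ over $[x_0,x_1]$. By \eqref{eq:euler} we can form the spliced arcs of $A_m=(F_{1/m})^m$. Let $\sigma_m$ be these arcs in the coordinates $(x,y)$. They tend in $C^\infty$ to the arc $\sigma$ of $\Gamma$ over $[x_0,x_1]$.

We check the hypotheses of Lemma \ref{lem:closing}. Condition (a) holds because $q$ is fixed, and (b) follows from $(*)$. By \eqref{eq:pendulum}, the distance between the two arcs is $O(\eps)$ in the coordinate $v$, so $e_m=O(\eps^2)$. Away from the ends the horizontal displacement is $\eps\kappa v+O(\eps^2)\ge c\eps$, and near the ends it is positive by $(*)$. This gives (c).
\end{proof}

We now fix a chain $\Gamma$ of a table $h$ and a corner $a$ of its lift. In \eqref{eq:FB} we take $0<j<q$. Let $\Lambda>1$ be the unstable eigenvalue of $dF(a)$.

We use the area-preserving form of Sternberg's theorem \cite{Ste,BLW}. It states that near a hyperbolic fixed point with positive eigenvalues, a $C^\infty$ area-preserving map $F$ admits a $C^\infty$ chart $\Theta$, with constant Jacobian $\pm1$, such that
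\[
\Theta^{-1}F\Theta(u,s)=\cN(u,s):=\bigl(ue^{\lambda(us)},\ se^{-\lambda(us)}\bigr).
\]
Here $\Theta(0)=a$, and $\lambda$ is smooth with $e^{\lambda(0)}=\Lambda$. We extend $\lambda$ to a positive function on $\R$. We choose the signs of $u$ and $s$ so that the links on the right and on the left of $a$ correspond to the positive $u$-axis and the positive $s$-axis.

Consider a function $w$ such that $\chi|_\Gamma$ has compact support in the link from $a$ to $Ba$, modulo $D$. From now on $T_\eps,F_\eps,B_\eps$ denote the maps of the table $h+\eps w$. Near the periodic orbit they do not depend on $\eps$. Take a small square $U$ centred at $0$, and set
\[
\Theta_\eps(z)=F_\eps^{-n}\Theta(\cN^nz)\qquad\text{whenever }\cN^nz\in U .
\]
The admissible integers $n$ form an interval, so the definition is consistent. The map $\Theta_\eps$ is defined on an $\cN$-invariant open set containing both axes. It is smooth in $(z,\eps)$, has the same Jacobian as $\Theta$, and satisfies $\Theta_\eps\cN=F_\eps\Theta_\eps$.

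The map $\Theta_0$ does not depend on $w$, and parametrizes the two links adjacent to $a$ by the positive half-axes. Therefore
\[
B^{-1}\Theta_0(u,0)=\Theta_0(0,\beta(u))
\]
for a decreasing diffeomorphism $\beta$ of $(0,\infty)$ with $\beta(\Lambda u)=\beta(u)/\Lambda$. Put
\[
\eps=\Lambda^{-m},\qquad Z_\eps(u,v)=(u,\eps v),\qquad \Psi_m=\Theta_\eps Z_\eps .
\]
On each compact subset of $\{u>0\}$, the map $\Psi_m$ is an embedding for large $m$.

\begin{lemma}\label{lem:rescale}
Let $W$ be any smooth function on $(0,\infty)$ with $W(\Lambda u)=W(u)$. One can choose $w$ so that the maps $L_m=\Psi_m^{-1}F_\eps\Psi_m$ and $M_m=\Psi_m^{-1}F_\eps^mB_\eps^{-1}\Psi_m$ converge to
\[
L(u,v)=(\Lambda u,v/\Lambda),\qquad M(u,v)=\Bigl(-\frac{v+W'(u)}{\beta'(u)},\ \beta(u)\Bigr).
\]
The convergence is $C^\infty$ on compact subsets of $\{u>0,\ v+W'(u)>0\}$.
\end{lemma}

\begin{proof}
We have $L_m=Z_\eps^{-1}\cN Z_\eps\to L$. Near a compact segment of the positive $u$-axis, and for a fixed large $n$, define
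\[
\cB_\eps=\cN^{-n}\Theta^{-1}F_\eps^{2n}B_\eps^{-1}\Theta\cN^{-n}.
\]
Then $\Theta_\eps\cB_\eps=B_\eps^{-1}\Theta_\eps$. The map $\cB_0$ has Jacobian $1$ and sends $(u,0)$ to $(0,\beta(u))$. Hence
\[
\cB_0(u,s)=\bigl(-s/\beta'(u)+O(s^2),\ \beta(u)+O(s)\bigr).
\]
By \eqref{eq:variation}, $\cB_\eps=\cB_0\circ(\id+\eps(-Q_s,Q_u)+O(\eps^2))$, where $Q=\pm\Sigma\circ\Theta\circ\cN^{-n}$ and the sign is the Jacobian of $\Theta$. An orbit in $\Gamma$ visits the link from $a$ to $Ba$ once every $q$ steps. Thus, for $n$ large,
\[
Q(u,0)=\pm\sum_{k\in\Z}\chi\bigl(\Theta_0(\Lambda^ku,0)\bigr).
\]
Take a smooth $\zeta$ with compact support in $(0,\infty)$ and $\sum_k\zeta(\Lambda^ku)=1$. Choose $w$ so that $\chi(\Theta_0(u,0))=\pm\zeta(u)W(u)$. Then $Q(u,0)=W(u)$, and
\[
\cB_\eps(u,\eps v)=\Bigl(-\eps\,\frac{v+W'(u)}{\beta'(u)}+O(\eps^2),\ \beta(u)+O(\eps)\Bigr).
\]
The product $E$ of these two coordinates is $O(\eps)$, so $e^{m\lambda(E)}=\eps^{-1}(1+O(m\eps))$. Since $M_m=Z_\eps^{-1}\cN^m\cB_\eps Z_\eps$ and $m\eps\to0$, the claim follows.
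\end{proof}

No smallness is required of $W$, although the tables $h+\eps w$ tend to $h$. We use this freedom to realise the staircase of Example \ref{ex:stairs}.

\begin{lemma}\label{lem:model}
Let $N\ge1$, $u_0>0$ and $u_n=u_0\Lambda^{n/N}$. For every large $\mu$ there are a function $W$ as in Lemma \ref{lem:rescale} and an increasing homeomorphism $G$ of $(0,\infty)$, with $G(\Lambda u)=\Lambda G(u)$, such that
\begin{itemize}
\item $G$ maps $[u_n,u_{n+1}]$ diffeomorphically onto $[u_{n+1},u_{n+2}]$, and $G^N(u)>\Lambda u$ on $(u_n,u_{n+1})$;
\item the graph of $Y=\beta\circ G^{-1}$ is invariant under $L$ and $M$, and $M$ induces $G$ on it;
\item the points $z_n=(u_n,Y(u_n))$ are hyperbolic fixed points of $A=L^{-1}M^N$, whose unstable and stable directions tend to the horizontal and the vertical as $\mu\to\infty$.
\end{itemize}
If $N=1$ and $u_0<k_-<k_+<u_1$ are given, we can also require $G(k_-)>\Lambda k_+$.
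\end{lemma}

\begin{proof}
Write $V=W'$. The orbits of $M$ are the sequences $(U_n,\beta(U_{n-1}))$ such that
\begin{equation}\label{eq:recurrence}
V(U_n)=-\beta(U_{n-1})-U_{n+1}\beta'(U_n).
\end{equation}
Put $b_n=-\beta'(u_n)>0$. The linearization of \eqref{eq:recurrence} at the sequence $(u_n)$ is
\begin{equation}\label{eq:jacobi}
b_{n-1}\xi_{n-1}+b_n\xi_{n+1}=\bigl(V'(u_n)+u_{n+1}\beta''(u_n)\bigr)\xi_n .
\end{equation}
We first define $V$ near each $u_n$, as an affine function. Its value is chosen so that $(u_n)$ solves \eqref{eq:recurrence}, and its slope so that $\xi_n^+=\mu^nu_n$ solves \eqref{eq:jacobi}. These germs satisfy $\Lambda V(\Lambda u)=V(u)$. So $M$ is defined near the points $z_n=(u_n,\beta(u_{n-1}))$, commutes with $L$, and sends $z_n$ to $z_{n+1}$. In particular $A$ fixes each $z_n$.

The positive sequence $c_n=b_nu_nu_{n+1}$ is $N$-periodic. Set
\[
\xi_n^-=\xi_n^+\sum_{k\ge n}\frac{\mu^{-2k-1}}{c_k}.
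\]
Then $b_n(\xi^+_{n+1}\xi^-_n-\xi^+_n\xi^-_{n+1})=1$ for all $n$, so $\xi^-$ also solves \eqref{eq:jacobi}. Moreover $\xi^\pm_{n+N}=\mu^{\pm N}\Lambda\xi^\pm_n$. Hence $(\xi_n^\pm,-b_{n-1}\xi^\pm_{n-1})$ are eigenvectors of $dA(z_n)$, with eigenvalues $\mu^{\pm N}$. The ratios $\xi^\pm_n/\xi^\pm_{n-1}$ are positive and of order $\mu^{\pm1}$. This proves the statement about the directions.

The local unstable and stable manifolds of the points $z_n$ are graphs over $u$, and they are permuted by $L$ and $M$. On them $M$ induces smooth germs $G^+$ and $G^-$, which commute with multiplication by $\Lambda$. These germs send $u_n$ to $u_{n+1}$, with derivatives $\xi^\pm_{n+1}/\xi^\pm_n$. For large $\mu$,
\[
0<(G^-)'(u_n)<\Lambda^{1/N}<(G^+)'(u_n).
\]
For $0\le n<N$ we can therefore choose a diffeomorphism $G:[u_n,u_{n+1}]\to[u_{n+1},u_{n+2}]$ which equals $G^+$ near $u_n$, equals $G^-$ near $u_{n+1}$, and satisfies $G(u)>\Lambda^{1/N}u$ in between. If $N=1$, we may give $G(k_-)$ any value in $(\Lambda k_+,u_2)$. Extend $G$ by $G(\Lambda u)=\Lambda G(u)$. The first statement follows.

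Now define, for all $u>0$,
\[
V(u)=-\beta(G^{-1}(u))-G(u)\beta'(u).
\]
This function is smooth away from the points $u_n$. On each side of $u_n$ it agrees with the affine germ chosen above, by \eqref{eq:recurrence} applied to orbits on the unstable or on the stable manifolds. So $V$ is smooth everywhere. It satisfies $\Lambda V(\Lambda u)=V(u)$. The integral of each of its two terms over $[c,\Lambda c]$ is independent of $c$. A change of variable in the first term then gives
\[
\int_c^{\Lambda c}V\,du=-\int_c^{\Lambda c}(\beta G'+G\beta')\,du=-\bigl[\beta G\bigr]_c^{\Lambda c}=0 .
\]
Thus a primitive $W$ of $V$ satisfies $W(\Lambda u)=W(u)$. By the definition of $V$, we have $M(u,Y(u))=(G(u),Y(G(u)))$. Finally $Y(\Lambda u)=Y(u)/\Lambda$, so $L$ preserves the graph too.
\end{proof}

A compact interval $K\subset\TT$ with non-empty interior is \emph{wandering} for an invariant curve if $g^k(K)\cap K=\emptyset$ for all $k\ge1$. For a chain, this means that $K$ lies under a link and that $F$ moves its left end beyond its right end. We can now prove the inductive step.

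\begin{prop}\label{prop:step}
Let $\Gamma$ be a chain of a table $h$, and let $\eta>0$. There are tables tending to $h$, with chains $\Gamma_m\to\Gamma$ whose periods tend to infinity, such that
\begin{itemize}
\item[(i)] every corner of $\Gamma$ is the limit of two distinct corners of $\Gamma_m$, whose sizes differ from its own by less than $\eta$.
\end{itemize}
In addition, we can require either one of the following:
\begin{itemize}
\item[(ii)] every link of $\Gamma_m$ projects onto an interval shorter than $\eta$;
\item[(iii)] a given interval $K$, wandering for $\Gamma$, is wandering for $\Gamma_m$.
\end{itemize}
\end{prop}

\begin{proof}
For (ii) we take $u_0=1$ and a large $N$, to be fixed in Step 3. For (iii) we choose $a$ so that $K$ lies under the link from $a$ to $Ba$. Then $K$ is the projection of $\Theta_0([k_-,k_+]\times\{0\})$, with $k_+<\Lambda k_-$. We take $N=1$ and $u_0\in(k_+/\Lambda,k_-)$, and use the last statement of Lemma \ref{lem:model}. In both cases we next choose a large $\mu$, to be fixed in Step 4. Lemmas \ref{lem:model} and \ref{lem:rescale} then give $G$, $W$ and $w$. Finally, $m$ tends to infinity through even integers, and $\eps=\Lambda^{-m}$.

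Set $B'=F_\eps^mB_\eps^{-1}$ and $F'=F_\eps^{-1}(B')^N$. These maps have the form \eqref{eq:FB}, with
\[
j'=mq-j,\qquad l'=mp-l,\qquad q'=Nj'-q,\qquad p'=Nl'-p .
\]
Indeed $j'p'-l'q'=jp-lq=1$. Note that $q'\to\infty$. In the chart $\Psi_m$, the maps $B'$ and $F'$ become $M_m$ and $A_m=L_m^{-1}M_m^N$, and $A_m\to A$.

The graph $\gamma$ of $Y$ over $[u_0,u_1]$ is a connection from $z_0$ to $z_1$ for $A$. Let $\gamma_m$ be the spliced arcs. Since $M_m$ commutes with $A_m$, uniqueness of the fixed point near $z_1$ gives $M_mz_0^m=z_1^m$. So $\sigma_m=\Psi_m\gamma_m$ joins a hyperbolic fixed point of $F'$ to its image under $B'$. We shall apply Lemma \ref{lem:closing} to these arcs, with $h_m=h+\eps w$ and $\sigma=\Theta_0([u_0,u_1]\times\{0\})$.

\smallskip
\emph{Step 1: condition (a).}
Since $0<j'<mq$, every integer $k\in[0,q']$ can be written as $k=nj'-\nu q+r$, with $1\le n\le N$, $0\le\nu\le m$ and $0\le r<q$. Up to a power of $D$, we then have
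\[
T_\eps^k\sigma_m=T_\eps^r\Theta_\eps(\alpha),\qquad \alpha=\cN^{-\nu}Z_\eps M_m^n\gamma_m .
\]
The arc $M_m^n\gamma_m$ tends in $C^\infty$ to the graph of $Y$ over $[u_n,u_{n+1}]$, where $Y>0$ and $Y'<0$. Parametrize it as $(e^t,Y_m(t))$. Then $\alpha(t)=(u(t),s(t))$ is given by
\begin{equation}\label{eq:alpha}
\log u=t-\nu\lambda(E),\qquad \log s=\log(\eps Y_m)+\nu\lambda(E),\qquad E=\eps e^tY_m(t).
\end{equation}
Uniformly in $\nu\le m$, we have $\nu(\lambda(E)-\lambda(0))=O(m\eps)$ in $C^1$. Put $R=1+\max(\Lambda^2u_0,\beta(u_0))$. For large $m$ we obtain
\begin{equation}\label{eq:cone}
0<u,s\le R,\qquad us\le C\eps,\qquad C^{-1}\le\frac{\dot u}{u}\le C,\qquad C^{-1}\le-\frac{\dot s}{s}\le C,
\end{equation}
with $C$ independent of $m$ and $k$. In particular $\alpha$ lies within $\sqrt{C\eps}$ of the union of the segments $[0,R]\times\{0\}$ and $\{0\}\times[0,R]$. The map $T^r\Theta_0$ sends these segments into closed links of $\Gamma$. Hence $T_\eps^k\sigma_m$ lies in an $o(1)$-neighbourhood of $\Gamma$.

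Let $\phi_\eps=x\circ T_\eps^r\Theta_\eps$. Closed links are graphs of smooth functions, so $\partial_u\phi_0>0$ on the first segment and $\partial_s\phi_0<0$ on the second. We claim that for large $m$
\[
\frac{d}{dt}\phi_\eps(\alpha(t))=\dot u\,\partial_u\phi_\eps+\dot s\,\partial_s\phi_\eps>0 .
\]
In a small fixed square around the origin, both terms are positive by \eqref{eq:cone}. Outside this square, one of $u,s$ is bounded below and the other is $O(\eps)$. The term belonging to the former is then positive and bounded below, and the other term is $O(\eps)$. This proves the claim, and with it (a).

\smallskip
\emph{Step 2: conditions (b) and (c).}
The maps $\Psi_m$ tend in $C^\infty$ to $(u,v)\mapsto\Theta_0(u,0)$. Both $\gamma_m$ and $A_m\gamma_m$ tend to $\gamma$. Hence $\sigma_m$ and $F'\sigma_m$ tend to $\sigma$ in $C^\infty$, and $e_m\to0$. Together with $(*)$, this gives (b).

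In the parameter $u$, the displacement $x(F'z)-x(z)$ along $\sigma_m$ tends uniformly to
\[
x\bigl(\Theta_0(\Lambda^{-1}G^N(u),0)\bigr)-x\bigl(\Theta_0(u,0)\bigr),
\]
which is positive on $(u_0,u_1)$. So the displacement has a positive lower bound away from the ends. Near the ends it is positive by $(*)$ and (a). This gives (c). Lemma \ref{lem:closing} now yields the tables and the chains $\Gamma_m$.

\smallskip
\emph{Step 3: properties (ii) and (iii).}
By \eqref{eq:alpha}, the monotone functions $\log u$ and $\log s$ vary along $\alpha$ by
\[
\frac{\log\Lambda}{N}+o(1)\qquad\text{and}\qquad\log\frac{\beta(u_{n-1})}{\beta(u_n)}+o(1).
\]
The function $u\beta'(u)/\beta(u)$ is invariant under $u\mapsto\Lambda u$, hence bounded. Since $u,s\le R$, every link of $\Gamma_m$ projects onto an interval of length at most $C_0/N+o(1)$. The constant $C_0$ depends only on $\Lambda$, $\beta$, $R$ and the gradients of the functions $\phi_0$ on the two segments. In particular it is independent of $N$ and $w$. Taking $N>C_0/\eta$ gives (ii).

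In case (iii), the interior of $\sigma_m$ covers $K$ for large $m$. By Step 2 and the last statement of Lemma \ref{lem:closing}, the return map on this link tends uniformly to $u\mapsto G(u)/\Lambda$. Since $G(k_-)/\Lambda>k_+$, the interval $K$ is wandering for $\Gamma_m$.

\smallskip
\emph{Step 4: property (i).}
On compact sets we have
\begin{equation}\label{eq:zoom}
\cN^{-m/2}Z_\eps=\sqrt\eps\,\bigl(\id+O(m\eps)\bigr).
\end{equation}
For $n=0,1$ and $0\le r<q$, consider the points
\[
T_\eps^rF_\eps^{-m/2}\Psi_m(z_n^m)=T^r\Theta\bigl(\cN^{-m/2}Z_\eps z_n^m\bigr).
\]
They lie on the periodic orbit of $\Gamma_m$. For each $r$, the two points are distinct and tend to $T^ra$. The one-sided tangents of $\Gamma_m$ at these points are the eigendirections of $dF'$. By \eqref{eq:zoom}, as $m\to\infty$ they tend to the images under $d(T^r\Theta)(0)$ of the eigendirections of $dA(z_n)$.

By Lemma \ref{lem:model}, as $\mu\to\infty$ these images tend to the images of the two axes. The latter are the one-sided tangents of $\Gamma$ at $T^ra$, and they are not vertical. So (i) holds if $\mu$ was chosen large enough and $m$ is then large.
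\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Kaloshin and Zhang \cite[Theorem 1.1(1)]{KZ} prove the following. Given a real analytic boundary with positive curvature, for every large $q$ there is an analytic boundary with a periodic curve of rotation number $1/q$. As $q\to\infty$, the parametrizations of these boundaries converge to the given one uniformly on a fixed complex strip, and hence in $C^\infty$. Analytic tables are dense, so we may assume that $\Omega$ has a periodic curve $\Gamma$.

Let $\mathcal X$ be the set of pairs $(h,f)$ such that $h$ is a table and the graph of $f$ is an invariant curve of $h$. It is relatively closed in an open subset of $C^\infty(\TT)\times C^0(\TT)$, so its topology is given by a complete metric. The circle map $g$ depends continuously on $(h,f)$ in the uniform topology. Let $\mathcal U_0\subset\mathcal X$ be any open neighbourhood of $(\Omega,\Gamma)$. By Proposition \ref{prop:start} it contains a chain. Fix $c>0$ smaller than the size of one of its corners.

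We say that a compact interval $J$ is \emph{$n$-bent} for $f$ if there are $x_-<\min J$ and $x_+>\max J$, with $x_+-x_-<1/n$, such that
\begin{equation}\label{eq:bent}
\left|\frac{f(x_+)-f(x)}{x_+-x}-\frac{f(x)-f(x_-)}{x-x_-}\right|>c\qquad\text{for all }x\in J .
\end{equation}
This is an open condition on $f$ in the uniform topology. It holds for every sufficiently small interval around a corner of size greater than $c$.

For $n\ge1$ we construct open sets $\mathcal U_n$, of diameter less than $1/n$, with $\overline{\mathcal U_n}\subset\mathcal U_{n-1}$. We also construct families $\mathcal J_n$ of $2^n$ disjoint compact intervals, with two members inside each member of $\mathcal J_{n-1}$. We require that
\begin{itemize}
\item[(1)] $\mathcal U_n$ contains a chain with a corner of size greater than $c$ over the interior of each $J\in\mathcal J_n$;
\item[(2)] each $J\in\mathcal J_n$ is $n$-bent for every element of $\mathcal U_n$;
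\item[(3)] for every element of $\mathcal U_n$, every forward orbit of $g$ meets every interval of length $3/n$.
\end{itemize}
We start with a family $\mathcal J_0$ consisting of one interval around the chosen corner.

Given stage $n-1$, apply Proposition \ref{prop:step} with (i) and (ii) to the chain in (1). We obtain a chain in $\mathcal U_{n-1}$ whose links project onto intervals shorter than $1/n$. It has two corners of size greater than $c$ over the interior of each member of $\mathcal J_{n-1}$. Let $\mathcal J_n$ consist of small disjoint $n$-bent intervals around these corners.

If $q$ is the period of the new chain, any $q$ consecutive points of an orbit meet every closed link. Their projections therefore meet every closed interval of length $2/n$. The maps $g,\dots,g^{q-1}$ depend continuously on the pair. Hence (1), (2) and (3) hold for a sufficiently small neighbourhood $\mathcal U_n$ of the new chain.

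By completeness, the sets $\mathcal U_n$ have a common element $(h,f)$. By (3), every orbit of its circle map $g$ is dense. So the rotation number is irrational, and by Poincar\'e's classification $g$ is conjugate to a rotation. By (2), the set $\bigcap_n\bigcup_{J\in\mathcal J_n}J$ is a Cantor set. At each of its points \eqref{eq:bent} holds with $x_\pm$ arbitrarily close, so $f$ is not differentiable there. The singular set is invariant under the diffeomorphism $T$. By minimality, any arc contains an iterate of a small Cantor subset of the set just found. This proves the first statement.

For the second statement, fix an interval $K$ which is wandering for the initial chain; any short interval under a link will do. Repeat the induction with (iii) in place of (ii). Then $K$ is wandering for all the chains, and we may take the $n$-th period greater than $n$. Replace (3) by the following open condition: for $1\le k\le n$, the map $g^k$ has no fixed point in $\TT$, and $g^k(K)\cap K=\emptyset$. The limit curve has no periodic point, $K$ is wandering for it, and (2) again gives a Cantor set of singular points.

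In both cases the limit pair lies in $\mathcal U_0$, which proves the last statement.
\end{proof}

The phase space of a billiard is a bounded annulus. We conclude by transferring the example to the infinite cylinder, by a standard extension of the generating function.

\begin{cor}
There is a $C^\infty$ exact area-preserving twist diffeomorphism of $\TT\times\R$ with an invariant graph on which the dynamics is minimal, and which is non-differentiable at uncountably many points of every arc.
\end{cor}

\begin{proof}
Take $(h,f)$ from the first part of Theorem \ref{thm:main}. By \eqref{eq:exact}, the billiard map is generated by
\[
\mathcal S(x_-,x_+)=2h\Bigl(\frac{x_-+x_+}{2}\Bigr)\sin\frac{x_+-x_-}{2},
\]
and $\partial_1\partial_2\mathcal S>0$ for $0<x_+-x_-<2\pi$. Choose a closed strip $|x_+-x_--\pi|\le d$, with $d<\pi$, containing the graph of $g$ in its interior. Extend $\partial_1\partial_2\mathcal S$ from this strip to a smooth positive function $\omega$ on $\R^2$. We take $\omega$ invariant under translation by $(2\pi,2\pi)$ and equal to $1$ outside a larger strip.

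Solve $\partial_1\partial_2\tilde{\mathcal S}=\omega$ with the Cauchy data of $\mathcal S$ on the line $x_+-x_-=\pi$. By uniqueness, $\tilde{\mathcal S}$ is invariant under the same translation and equals $\mathcal S$ on the strip. It generates a twist diffeomorphism of $\TT\times\R$ which agrees with $T$ near the graph of $f$.
\end{proof}

\end{document}
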